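\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Invariant measures of sublinear entropy]{Semigroup actions on
the circle and invariant measures of sublinear entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A44, 37A35, 11J87, 11L07}
\keywords{Measure rigidity, circle endomorphism, zero entropy,
subspace theorem, exponential sum}

\begin{abstract}
Let $\Gamma$ be the semigroup generated by $r$ pairwise coprime
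integers, acting on $\T=\R/\Z$. By Rudolph's theorem, an ergodic
$\Gamma$-invariant measure other than Lebesgue measure is essentially
carried by $e^{o(L)}$ intervals of length $e^{-L}$. We show that
$\exp(L^\delta)$ intervals suffice, with $\delta=O(1/\log r)$. Thus,
for large $r$, measure rigidity extends to measures of zero entropy
and stretched exponential complexity. The result is uniform in the
measure. It implies that all but $\exp((\log N)^\delta)$ residues
modulo $N$ have nearly equidistributed $\Gamma$-orbits, for every
large $N$ prime to the generators.
\end{abstract}
\maketitle

\section{Introduction and main results}

Fix pairwise coprime integers $q_1,\ldots,q_r\geq2$, $r\geq2$, and let
$\Gamma$ be the semigroup they generate, acting on $\T=\R/\Z$ by
multiplication. Furstenberg \cite{F} showed that every infinite
$\Gamma$-invariant subset of $\T$ is dense. He also conjectured that
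every ergodic $\Gamma$-invariant probability measure is either
finitely supported or equal to Lebesgue measure $m$.

The topological statement was carried over to commutative semigroups
of toral endomorphisms by Berend \cite{B}. Guivarc'h and Urban
\cite{GU} proved it by random walk methods for strongly irreducible
semigroups containing a proximal and expanding element. For such
non-commutative groups of automorphisms the invariant, and even the
stationary, measures have since been classified \cite{BFLM,BQ,FV}.
The original commutative problem is still open.

After work of Lyons \cite{L}, Rudolph \cite{R} proved the conjecture
for measures of positive entropy. Johnson \cite{J} removed the
coprimality assumption, Host \cite{H} found a pointwise version, and
Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} found an
effective one. Much less is known in zero entropy. Einsiedler and Fish
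\cite{EF} need no entropy assumption, but their semigroups contain a
power of $N$ elements up to $N$, and so are never finitely generated.
Hochman \cite{Ho} obtained density, though not equidistribution, of
typical orbits of one multiplier. Very recently Kadyrov \cite{K}
proved that, with five multipliers, non-atomic invariant measures form
a closed set and ergodic distal ones are finitely supported.

Positive entropy means that typical intervals of length $e^{-L}$ have
measure at most $e^{-cL}$. We show that, if there are enough
generators, $cL$ can be replaced by any prescribed power of $L$.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let
$\delta>C_0/\log r$, and let $\nu\neq m$ be an ergodic
$\Gamma$-invariant probability measure on $\T$. Then for every
$\varepsilon>0$ and all large $L$, some union of at most
$\exp(L^\delta)$ intervals of length $e^{-L}$ has $\nu$-measure at
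least $1-\varepsilon$.
\end{theorem}

To our knowledge this is the first power saving in the entropy
hypothesis for a finitely generated semigroup. We deduce it from a
statement in which the measure may vary and need not be ergodic. Here
$\|\cdot\|$ is the distance to $0$ in $\T$.

\begin{theorem}\label{uniform}
Let $\delta>C_0/\log r$. Let $\nu_n$ be $\Gamma$-invariant probability
measures on $\T$, let $L_n\to\infty$, and put
\[
\alpha=\liminf_n\ \nu_n\Big\{x:\
\nu_n\{y:\|y-x\|\leq e^{-L_n}\}\leq\exp(-L_n^\delta)\Big\}.
\]
Then every weak limit $\nu$ of $(\nu_n)$ satisfies $\nu\geq\alpha m$.
\end{theorem}

Applied to finitely supported measures, this gives bounds for
exponential sums. Write $\chi(x)=e^{2\pi ix}$.

\begin{corollary}\label{sums}
Let $\delta>C_0/\log r$ and $\varepsilon>0$. Let $N$ be sufficiently
large and prime to $q_1\cdots q_r$, and let $\Gamma_N$ be the image of
$\Gamma$ in $(\Z/N\Z)^*$.
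\begin{itemize}
\item[(a)] For all but at most $\exp((\log N)^\delta)$ residues $a$
modulo $N$,
\[
\Big|\sum_{h\in\Gamma_N}\chi(ah/N)\Big|\leq\varepsilon|\Gamma_N|.
\]
\item[(b)] If $H\supset\Gamma_N$ is a subgroup of order at least
$\exp((\log N)^\delta)$, then
$|\sum_{h\in H}\chi(ah/N)|\leq\varepsilon|H|$ for every $a$ prime to
$N$.
\end{itemize}
\end{corollary}

For example, take $\delta=1/10$ and let $q_1,\ldots,q_r$ be the first
$r$ primes, with $r$ a suitable constant. Then the subgroups of order
at least $\exp((\log N)^{1/10})$ that contain these primes are
asymptotically equidistributed. For arbitrary subgroups and prime $N$,
the sum-product estimates of \cite{BGK,Bo} give cancellation down to
order $\exp(C\log N/\log\log N)$. In (a), Parseval's identity only
bounds the number of exceptions by $N/(\varepsilon^2|\Gamma_N|)$.

We do not prove Furstenberg's conjecture. Our results have content
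only for large $r$, and they say nothing about $\times2,\times3$.

Let us describe the method. We lift the action to a solenoid and
observe a point through a \emph{window}, which prescribes a precision
at each of $r+1$ places. We call these places the \emph{faces} of the
window. Among families of measures showing much information in most
windows, we choose one whose Fourier coefficients are extremal. From
it we extract a large set $\mathcal X$ and a point $a$ such that
$\mathcal X$ and $\mathcal X+a$ both have nearly extremal Fourier
coefficients. This forces the orbit of $a$ to stay close to $0$ for a
positive proportion of the time, which is impossible for Diophantine
reasons.

The pair $(\mathcal X,a)$ comes from the pigeonhole principle,
provided that information is gained through several faces at once. So
the main task is to show that it is not usually gained in a jump
across a single face. Jumps of moderate size are rare by a packing
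argument in dimension $r$. Very large jumps are rare by the subspace
theorem.

Comparing two points which agree in a long window goes back to Host
\cite{H}. The pair $(\mathcal X,a)$ replaces, in zero entropy, the
product structure of conditional measures of Einsiedler and Katok
\cite{EK}. We use two outside results: the $p$-adic subspace theorem,
and a counting estimate from the preprint \cite{K}. Both are stated in
Sect.~\ref{dioph}.

Sect.~\ref{prelim} introduces windows and states the basic tool,
Theorem \ref{tool}. Sect.~\ref{dioph} contains the Diophantine
estimates, and Sect.~\ref{growth} the study of jumps. In
Sect.~\ref{extremal} we construct $(\mathcal X,a)$ and prove Theorem
\ref{tool}. The results above are deduced in Sect.~\ref{proof}.

\section{Windows, information, systems}\label{prelim}

For $\delta>1$ the results above are trivial, since $\T$ is covered by
$O(e^L)$ intervals of length $e^{-L}$. Enlarging $C_0$, we may
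therefore assume that $r$ exceeds a large absolute constant. The
letter $C$ denotes absolute constants. It is important that they
depend neither on $r$ nor on the $q_i$.

Put $q=q_1\cdots q_r$ and $\mathbf Q_0=\R$. For $1\leq i\leq r$ let
$\mathbf Q_i=\prod_{\mathfrak p|q_i}\Q_{\mathfrak p}$ and
$\mathbf Z_i=\prod_{\mathfrak p|q_i}\Z_{\mathfrak p}$. The group
generated by the $q_i$ acts by multiplication on the solenoid
\[
X=(\mathbf Q_0\times\cdots\times\mathbf Q_r)/\Z[1/q].
\]
Each $x\in X$ has a lift $\tilde x$ with $\tilde x_i\in\mathbf Z_i$ for
all $i\geq1$, and we put $\pi(x)=\tilde x_0\bmod1$. The map
$\pi:X\to\T$ is the natural extension, so every $\Gamma$-invariant
measure on $\T$ lifts to an invariant measure on $X$.

A \emph{window} is a vector $c=(c_0,\ldots,c_r)\in\R^{r+1}$. Its
\emph{size} is $|c|=\sum c_v$. Windows are ordered coordinatewise,
with join $\vee$ and meet $\wedge$. Let $\ee_0,\ldots,\ee_r$ be the
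standard basis, and put
\[
\bb=\frac{\ee_0+\cdots+\ee_r}{r+1},\qquad t=r^{-1/2},\qquad
\Pi=\{p\in\R^{r+1}:|p|=0\}.
\]
On $\Pi$ we use the coordinates $p_1,\ldots,p_r$ to define cubes,
Lebesgue measure and the sup-distance. With $\|\cdot\|_1$ taken over
all $r+1$ coordinates, we have
\[
|p\vee p'|=-|p\wedge p'|=\tfrac12\|p-p'\|_1\geq\|p-p'\|_\infty
\qquad(p,p'\in\Pi).
\]

Given a window $c$, put $k_i=\lceil c_i/\log q_i\rceil$ and
\[
\tilde B(c)=\big[-e^{-\lceil c_0\rceil},e^{-\lceil c_0\rceil}\big]
\times\prod_{i\geq1}q_i^{k_i}\mathbf Z_i,\qquad
x(c)=\pi\big(q_1^{-k_1}\cdots q_r^{-k_r}x\big).
\]
Let $B(c)$ be the image of $\tilde B(c)$ in $X$. When $z\in X$ and a
lift $\tilde z$ are fixed, we say that $\xi\in\Z[1/q]$ \emph{carries}
$c$ if $\tilde z-\xi\in\tilde B(c)$. Thus $z\in B(c)$ if and only if
some $\xi$ carries $c$. The set of windows carried by one $\xi$ is
stable under joins and under passing to smaller windows.

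\begin{lemma}\label{windows}
Let $c,c'$ be windows.
\begin{itemize}
\item[(i)] If $c\leq c'$ then $B(c')\subset B(c)$. Also $B(c)=-B(c)$
and $B(c)+B(c)\subset B(c-\ee_0)$.
\item[(ii)] Suppose $|c\wedge c'|\geq1$. If $\xi$ carries $c$ and
$\xi'$ carries $c'$, then $\xi=\xi'$. In particular,
$B(c)\cap B(c')=B(c\vee c')$.
\item[(iii)] $B(c)=\{x:\|x(c)\|\leq\eta(c)\}$, where
$e^{-|c|-1}/q\leq\eta(c)\leq e^{-|c|}$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is clear, and (iii) holds with
$\eta(c)=e^{-\lceil c_0\rceil}\prod q_i^{-k_i}$. For (ii), put
$d=c\wedge c'$. Then $\xi-\xi'$ is an integer multiple of a rational
number which is at least $e^{d_1+\cdots+d_r}$, while
$|\xi-\xi'|\leq2e^{-d_0}$. Since $e^{|d|}>2$, it is zero.
\end{proof}

If $|c|\geq0$, divide $\T$ into $\lceil1/\eta(c)\rceil$ equal half-open
arcs. Their preimages under $x\mapsto x(c)$ are the \emph{$c$-cells}.
Two points of one cell differ by an element of $B(c)$. The set $x+B(c)$
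lies in the five consecutive cells centred at the cell of $x$.

For a probability measure $\rho$ on $X$, define the \emph{information}
\[
I(x,c)=I_\rho(x,c)=-\log\rho(x+B(c)).
\]
It is a non-decreasing function of $c$.

\begin{lemma}\label{low}
Let $c^1,\ldots,c^N$ be windows of non-negative size, and let
$\lambda\geq0$. Each set $\{x:I(x,c^i)\leq\lambda\}$ meets at most
$25e^\lambda$ of the $c^i$-cells. Moreover, the set of $x$ such that
\[
I(x,c^i)\leq\lambda\ \text{ for all }i\qquad\text{and}\qquad
\rho\Big(\bigcap_i(x+B(c^i))\Big)\leq e^{-2N\lambda}
\]
has measure at most $(25e^{-\lambda})^N$.
\end{lemma}
\begin{proof}
If $I(x,c^i)\leq\lambda$, one of the five cells around $x$ has measure
at least $e^{-\lambda}/5$. There are at most $5e^\lambda$ such cells,
which gives the first assertion. The second set therefore meets at most
$(25e^\lambda)^N$ atoms of the common refinement of the partitions.
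Each of these atoms has measure at most $e^{-2N\lambda}$.
\end{proof}

Let $\delta>0$. A \emph{$\delta$-system} is a sequence
$(\rho_n,\Omega_n,L_n)$ with the following properties.
\begin{itemize}
\item $\rho_n$ is a probability measure on $X$, not necessarily
invariant, and $L_n\to\infty$.
\item $\Omega_n\subset\Pi$ is a cube of side $\Lambda_n$, where
$\Lambda_n/L_n\to\infty$ and $\Lambda_n\leq L_n^2$.
\item Let $x$ have law $\rho_n$, and let $p$ be independent of $x$ and
uniform in $\Omega_n$. Then, for every $\delta'<\delta$,
\[
\PP\big(I_{\rho_n}(x,p+L_n\bb)\geq L_n^{\delta'}\big)\to1.
\]
\end{itemize}
The \emph{bias} of the system is
\[
\limsup_n\ \avg_{p\in\Omega_n}|\hat\rho_n(p)|,\qquad\text{where }
\hat\rho(p)=\int\chi(x(p))\,d\rho(x).
\]

\begin{theorem}\label{tool}
If $r$ is large and $\delta>100/\log r$, then every $\delta$-system has
bias zero.
\end{theorem}

We usually omit the index $n$. In a $\delta$-system, call $x$
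\emph{regular} if
\begin{equation}\label{regular}
I(x,c^i)\leq\lambda\ \ (1\leq i\leq N)\quad\Longrightarrow\quad
\rho\Big(\bigcap_i(x+B(c^i))\Big)\geq e^{-3N\lambda}.
\end{equation}
Here $N\geq1$ and $\lambda\geq L^{\delta/2}$ are arbitrary, and the
$c^i$ are any windows of non-negative size whose coordinates are within
$L^3$ of those of the centre of $\Omega$. These windows give at most
$L^{4(r+1)}$ different sets $B(c)$. Apply Lemma \ref{low} with
$\lceil\lambda\rceil$ and sum over all choices. This shows that the
irregular points have measure $o(1/L)$. The random variables considered
below are $O(\log L)$, so irregular points can be ignored in all
expectations.

\section{Rational approximations and boundary estimates}\label{dioph}

Let $M\geq1$ be an integer. We call $j\geq0$ \emph{$M$-exceptional} if,
for some $\tilde z$, there are $M^2+1$ distinct elements
$\xi_i\in\Z[1/q]$ carrying windows $c^i$ with
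\[
|c^i|\geq2^j\ \text{ for all }i,\qquad
\Big|\bigvee_ic^i\Big|\leq M2^j.
\]

\begin{proposition}\label{count}
The number of $M$-exceptional integers is $O(M^4)$. The implied
constant depends only on $q_1,\ldots,q_r$.
\end{proposition}

The threshold $M^2$ does not depend on the multipliers. To obtain this
we combine the two results below. The second is proved in \cite{K} by
the method of Faltings and W\"ustholz \cite{FW}.

\begin{theorem}[Schmidt, Schlickewei \cite{S}; see
{\cite[Corollary 7.2.5]{BG}}]\label{subspace}
Let $S$ be a finite set of places of $\Q$ containing $\infty$, and let
$\varepsilon>0$. For $\mathfrak p\in S$, let
$F_{1,\mathfrak p},\ldots,F_{k,\mathfrak p}$ be independent rational
linear forms in $k$ variables. Then the non-zero $S$-integral vectors
$y$ with
\[
\prod_{\mathfrak p\in S}\prod_i|F_{i,\mathfrak p}(y)|_{\mathfrak p}<
\Big(\prod_{\mathfrak p\in S}\max_i|y_i|_{\mathfrak p}\Big)^{-\varepsilon}
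\]
lie in finitely many proper subspaces of $\Q^k$.
\end{theorem}

\begin{theorem}[Kadyrov {\cite[Proposition 2.1]{K}}]\label{kadyrov}
For a finite set $\mathcal P$ of primes there is a constant
$C_{\mathcal P}$ such that, for every large integer $A$, all but
$O_{\mathcal P}(A^3\log A)$ integers $j\geq2$ have the following
property. For every real $y$, there are at most $C_{\mathcal P}A$
reduced fractions $a/b$ such that $b$ is composed of primes of
$\mathcal P$ and
\[
b\leq2^{A2^j},\qquad 2^j\leq-\log_2|by-a|<2^{j+1}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{count}]
Let $\|\cdot\|_{(0)}$ be the absolute value on $\R$. For $v\geq1$, put
$\|y\|_{(v)}=\inf\{q_v^{-k}:y\in q_v^k\mathbf Z_v\}$. We only use the
inequalities $\|\tilde z_v-\xi_i\|_{(v)}\leq e^{-c^i_v}$.

Multiplying $\tilde z$ and the $\xi_i$ by a product of powers of the
$q_v$ translates all the $c^i$ by one element of $\Pi$. So we may assume
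that $c^+=\bigvee c^i$ satisfies $-\log q_v<c^+_v\leq0$ for $v\geq1$.
Subtracting an element of $\Z[1/q]$, we may also assume
$\tilde z_v\in\mathbf Z_v$ for $v\geq1$.

\emph{Large $M$.} Write $\xi_i=a_i/b_i$ in lowest terms. Then
$b_i\leq\exp(-\sum_{v\geq1}c^i_v)$. Hence, once $2^j$ is large in terms
of $q$,
\[
b_i\leq qe^{M2^j}\leq2^{2M2^j},\qquad |b_i\tilde z_0-a_i|\leq e^{-2^j}.
\]
Since $|\xi_i-\xi_{i'}|\geq1/(b_ib_{i'})$, all but at most one of the
numbers $-\log_2|b_i\tilde z_0-a_i|$ are less than $4M2^j$. They
therefore fall into $O(\log M)$ consecutive dyadic ranges. For large
$M$, one of these ranges contains more than $2C_{\mathcal P}M$ of them.
By Theorem \ref{kadyrov} with $A=2M$, this happens for
$O(M^3\log^2M)$ values of $j$.

\emph{Fixed $M$.} It remains to show that for each $M$ only finitely
many $j$ are $M$-exceptional. Suppose not. Along a subsequence the
bounded numbers $c^i_v/2^j$ converge to limits $w_{i,v}$, and
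\[
\sum_vw_{i,v}\geq1,\qquad\sum_v\max_iw_{i,v}\leq M.
\]
Let $U$ be the space of rational linear forms $\sum a_iX_i$ with
$\sum a_i=0$. After a further extraction, every form in $U$ that
vanishes at $(\xi_i)$ for infinitely many $j$ does so for all $j$. Let
$U_0$ be the space of these forms. For a set $A$ of indices, let
$E_A\subset U/U_0$ be spanned by the $X_i-X_{i'}$ with $i,i'\in A$, and
put $k(A)=\dim E_A$. The $\xi_i$ are distinct, so $k(A)\geq1$ when
$\#A\geq2$.

There is a set $A$ with $\#A>M$ such that
\begin{equation}\label{dense}
k(A')\geq k(A)\,\frac{\#A'-1}{\#A-1}\qquad(A'\subset A).
\end{equation}
Indeed, if $\dim U/U_0\geq M$, take $A$ with $\#A-1=k(A)=M$. Otherwise
take $A$ maximizing $(\#A-1)/k(A)$. This maximum is at least $M^2/M$.

Put $k=k(A)$. For each $v$, list $A$ as $i_1,i_2,\ldots$ in order of
decreasing $w_{i,v}$. Choose a basis of $E_A$ greedily from the forms
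$X_{i_s}-X_{i_1}$, $s=2,3,\ldots$. We have
\[
\|\xi_{i_s}-\xi_{i_1}\|_{(v)}\leq\exp\big(-(w_{i_s,v}-o(1))2^j\big).
\]
By \eqref{dense} and summation by parts, the chosen weights $w_{i_s,v}$
have sum at least $\frac{k}{\#A-1}\sum_{s\geq2}w_{i_s,v}$. The total
over all $v$ is thus at least $k(\#A-M)/(\#A-1)>0$.

Let $y\in\Z[1/q]^k$ be the vector of values at $(\xi_i)$ of the basis
chosen for $v=0$. It is non-zero, and at each place dividing $q\infty$
its norm is at most $\exp(O(2^j))$. Apply Theorem \ref{subspace}, using
the basis chosen for $v$ at all places belonging to $v$. Then
infinitely many of the vectors $y$ lie in one proper subspace. This
contradicts the definition of $U_0$.
\end{proof}

A \emph{slice} is a translate of an $8$-dimensional coordinate subspace
of $\Pi$. It is \emph{transverse to $v$} if $p_v$ is not constant on
it.

\begin{proposition}\label{boundary}
There is a summable sequence $\varepsilon_j\geq0$, depending on the
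multipliers, with the following property. Let $z\in X$ and $M\geq1$,
and let $c$ be a window of size $\ell\in[2^j,2^{j+1})$. Consider a cube
of side $M\ell$ in a slice transverse to $v$. Then an $\ell$-separated
set of points $p$ of this cube satisfying
\[
z\in B(p+c)\setminus B(p+c+\ell\ee_v)
\]
has at most $(\varepsilon_j+C/M)M^8$ elements. In particular, the set
of all such $p$ has relative measure at most $C(\varepsilon_j+1/M)$.
\end{proposition}
\begin{proof}
Let $M_j\leq\infty$ be maximal such that $j$ is not $M'$-exceptional for
any $M'\leq M_j$. By Proposition \ref{count}, there are $O(M^5)$
integers $j$ with $M_j<M$. So $M_j\to\infty$, and $\sum M_j^{-6}$
converges once finitely many terms are omitted. For small $j$ we take
$\varepsilon_j=2^8$. Assume now that $j$ is large.

Group the points $p$ according to the element $\xi$ carrying $p+c$. Two
points of one group satisfy $p'_v<p_v+\ell$, since otherwise $\xi$
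would carry $p+c+\ell\ee_v$. Say that a group has type $i\geq0$ if its
diameter lies in $[2^i\ell,2^{i+1}\ell)$, and give singletons type $0$.
A group of type $i$ lies in a slab of width $\ell$, so it has at most
$C2^{7i}$ points. Its element $\xi$ carries a join of at most two of
its windows which has size at least $2^{i+j}$.

Let $R\geq1$ be an integer. For the groups of type $i$ meeting a given
subcube of side $R2^i\ell$, the join of all their windows has size at
most $C_1R2^{i+j}$, where $C_1$ is an absolute integer. So there are at
most $(C_1R)^2$ such groups if $C_1R\leq M_{i+j}$. Choose
$R=\min(\lfloor M_{i+j}/C_1\rfloor,\lceil M/2^i\rceil)$. Then the number
of groups of type $i$ is at most
\[
C(M/2^i)^8R^{-6}\leq C(M/2^i)^8M_{i+j}^{-6}+C(M/2^i)^2.
\]
Multiply by $C2^{7i}$ and sum over $2^i\leq M$. This proves the
proposition with $\varepsilon_j=C\sum_i2^{-i}M_{i+j}^{-6}$.
\end{proof}

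The next statement is a variant of the nonconcentration theorem of
\cite{K}.

\begin{corollary}\label{noncon}
Let $\Omega\subset\Pi$ be a cube of side $\Lambda\geq\ell$. Suppose that
$a\notin B(p+\ell\ee_0)$ for all $p\in\Omega$. Then, for every
$j_0\geq0$, the set $\{p\in\Omega:a\in B(p+2^{j_0}\ee_0)\}$ has relative
measure at most $C\sum_{j\geq j_0}\varepsilon_j+C\ell/\Lambda$.
\end{corollary}
\begin{proof}
For $p$ in this set there is $j\geq j_0$ with $2^j<\ell$ and
$a\in B(p+2^j\ee_0)\setminus B(p+2^{j+1}\ee_0)$. Apply Proposition
\ref{boundary} in parallel slices, with $M=\Lambda/2^j$, and sum over
$j$.
\end{proof}

We shall also need cubes lying just beyond two faces $v\neq w$ of the
window $\bb$. Choose four further indices $u_1,\ldots,u_4$. Define
$\sigma^0\in\Pi$ by
\[
\sigma^0_v=\tfrac1{r+1}+\tfrac52t,\qquad
\sigma^0_w=\big(1+\tfrac\theta2\big)\big(\tfrac1{r+1}+t\big),\qquad
\theta=r^{-2},
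\]
by $\sigma^0_u=\frac1{2(r+1)}$ for $u\notin\{v,w,u_1,\ldots,u_4\}$, and
by $\sigma^0_{u_1}=\cdots=\sigma^0_{u_4}$. This last common value is at
most $-1/10$.

Let $K$ be a large integer. For $k\in\Z^3\cap[0,K^4/10)^3$, let
$\omega_{v,w}(k)\subset\Pi$ be the cube of side $K^{-4}r^{-2}$ centred at
\[
\sigma^0+K^{-4}\sum_{i=1}^3k_i(\ee_{u_i}-\ee_{u_4}).
\]
We write $2\omega$ for the cube concentric with $\omega$ of twice the
side.

\begin{lemma}\label{free}
Let $K$ be large in terms of $r$, and let $\ell$ be large in terms of
$K$ and the multipliers. Let $p\in\Pi$, and suppose that
\[
z\in B(p+\ell\bb)\setminus B\big(p+\ell(\bb+2t\ee_v+t\ee_w)\big).
\]
Then for more than half of the indices $k$ we have
\[
z\notin B\big(p+\ell(\sigma+K^{-5}\bb)\big)\qquad
\text{for all }\sigma\in2\omega_{v,w}(k).
\]
\end{lemma}
\begin{proof}
In this proof a vector $c$ stands for the window $p+\ell c$. Let $\xi_0$
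carry $\bb$. For each bad index $k$, choose
$\sigma_k\in2\omega_{v,w}(k)$ and $\xi_k$ carrying $\sigma_k+K^{-5}\bb$.
We have $\xi_k\neq\xi_0$, because
$\bb\vee\sigma_k\geq\bb+2t\ee_v+t\ee_w$.

Group the bad indices according to $\xi_k$. Suppose that $k,k'$ lie in
one group and $\|k-k'\|_\infty=h\geq1$. Then $\xi_k$ carries
$\sigma_k\vee\sigma_{k'}$, which has size at least $hK^{-4}/2$. This
vector exceeds $\bb$ only in the coordinates $v$ and $w$, by at most
$5t$ in total. So Lemma \ref{windows}(ii) gives $h\leq11tK^4$.

The join of all the vectors $\sigma_k+K^{-5}\bb$ has size at most $1$.
As $\ell$ is large, Proposition \ref{count} shows that there are at most
$CK^{10}$ groups. For the same reason, at most $C(K^4/2^i)^2$ groups have
diameter in $[2^i,2^{i+1})$. Each of the latter has at most $C8^i$
elements. Summing over $2^i\leq11tK^4$, we find at most
$CK^{10}+CtK^{12}$ bad indices. There are at least $K^{12}/1000$ indices
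in all, and $t=r^{-1/2}$ is small.
\end{proof}

\section{Growth of information and jumps across a face}\label{growth}

Fix a $\delta$-system with $0<\delta\leq1$. Let $Y(x,c)$ be
$\log I(x,c)$ truncated to the interval
$[\frac\delta2\log L,\delta\log L]$. Thus $I\leq e^Y$ unless $Y$ is at
the upper endpoint, and $I\geq e^Y$ unless $Y$ is at the lower endpoint.
With $x$ and $p$ random as in Sect.~\ref{prelim}, put
\[
D(u)=\delta-\frac{Y(x,p+L^u\bb)}{\log L},\qquad0\leq u\leq1.
\]
This is a non-negative, non-increasing function of $u$, and
$\E D(1)\to0$. We pass to a subsequence along which $\E D(u)$ converges
for every $u$. We call $\tau\in(0,1/4)$ \emph{admissible} if the limit
function is continuous at $1-\tau$. For admissible $\tau$, put
\[
g_n=\E D(1-\tau)/\tau,\qquad g=\lim g_n.
\]

Let $u$ be uniform in $[1-\tau,1]$ and independent of $(x,p)$, and put
$\ell=L^u$. For $c\in\R^{r+1}$ we write
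\[
B[c]=B(p+\ell c),\qquad I[c]=I(x,p+\ell c),\qquad Y[c]=Y(x,p+\ell c).
\]
Apply the identity
\begin{equation}\label{identity}
\int_a^b\big(\varphi(s+k)-\varphi(s)\big)\,ds
=\int_b^{b+k}\varphi-\int_a^{a+k}\varphi
\end{equation}
to the non-decreasing function $\varphi(s)=Y(x,p+e^sc)$. It gives
\begin{equation}\label{tele}
\E\big(Y[Ac]-Y[c]\big)\leq g_n\log A\qquad(c\geq\bb,\ A\geq1).
\end{equation}
Put $Q=1+(r+1)t\geq\sqrt r$, so that $Q\bb=\bigvee_v(\bb+t\ee_v)$.
Averaging over $u$ alone, \eqref{identity} also gives
\begin{equation}\label{lower}
\E_u\big(Y[Q\bb]-Y[\bb]\big)\geq\frac{\log Q}{\tau}
\Big(D\Big(1-\tau+\frac{\log Q}{\log L}\Big)-D(1)\Big).
\end{equation}
The expectation of the right side tends to $g\log Q$.

We split this growth into a part gained across one face and a part that
needs several faces. Namely, $Y[Q\bb]-Y[\bb]\leq J+J'$, where
\[
J=\max_vY[\bb+3t\ee_v]-Y[\bb],\qquad
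J'=\Big(Y[Q\bb]-\max_vY[\bb+3t\ee_v]\Big)_+.
\]
For regular $x$, \eqref{regular} and Lemma \ref{windows}(ii) give
$J'\leq\log(3r+3)$.

\begin{proposition}\label{jumps}
For every admissible $\tau$ we have $g\leq3$. If $g\geq33/\log r$, then
\[
\liminf_n\PP(J'\geq\log100)\geq4/\log r.
\]
Moreover, $\limsup_n\E\big(D(1-\tau)^2\big)=o(\tau)$ as $\tau\to0$
through admissible values.
\end{proposition}

The proof rests on three lemmas. The first turns a bound for each level
of $Y[\bb]$ into a bound for all levels together.

\begin{lemma}\label{level}
Let $M\geq1$ and $\gamma>0$, and let $\mathcal E$ be an event. Suppose
that, for each $(x,\ell)$ for which $\mathcal E$ can occur, $\Omega$ is
divided into cubes of side at most $2M\ell$. These may be
$r$-dimensional or lie in parallel slices. Suppose that in each cube,
and for each integer $y$, the set $\mathcal E\cap\{y-1<Y[\bb]\leq y\}$
has relative measure at most $\gamma$. Then
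\[
\PP(\mathcal E)\leq\sqrt\gamma\,\big(3+g_n\log(5r^2M)\big).
\]
\end{lemma}
\begin{proof}
We may assume $\gamma\leq1$. Let $Y^*$ be the supremum of $Y[\bb]$ over
the cube containing $p$. Then $Y^*\leq Y[5r^2M\bb]$. The part of
$\mathcal E$ where $Y^*-Y[\bb]\leq\gamma^{-1/2}$ has probability at most
$\gamma(\gamma^{-1/2}+2)$. For the rest, use Markov's inequality and
\eqref{tele}.
\end{proof}

\begin{lemma}\label{collar}
We have $\limsup_n\PP(J\geq3)\leq Cr^{-1/4}(1+g\log r)$.
\end{lemma}
\begin{proof}
Fix a regular $x$, a value of $\ell$ and an integer $y$, and put
$\lambda=e^y$. Divide $\Omega$ into equal cubes of side between $r\ell$
and $2r\ell$. Let $E$ be the set of $p$ in one of these cubes with
$J\geq3$ and $y-1<Y[\bb]\leq y$. We can partition $E$ into sets
$E_0,\ldots,E_r$ such that, on $E_v$,
\[
I[\bb]\leq\lambda,\qquad I[\bb+3t\ee_v]>e^2\lambda>6\lambda.
\]
We claim that
\begin{equation}\label{wall}
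p\in E_v,\quad p'\in E,\quad\|p-p'\|_1\leq\ell\quad\Longrightarrow\quad
p'_v<p_v+3t\ell.
\end{equation}
Indeed, the meet of $p+\ell\bb$ and $p'+\ell\bb$ has size at least
$\ell/2$. By \eqref{regular}, their join has information at most
$6\lambda$. So the join cannot dominate $p+\ell(\bb+3t\ee_v)$.

Let $H=\lfloor1/(24t)\rfloor$. The sets
\[
E_v+6t\ell h\,(\ee_v-\bb),\qquad0\leq v\leq r,\quad1\leq h\leq H,
\]
are pairwise disjoint. To see this, suppose that
$p+6t\ell h(\ee_v-\bb)=p'+6t\ell h'(\ee_{v'}-\bb)$, where $p\in E_v$,
$p'\in E_{v'}$, $h\geq h'$ and $(v,h)\neq(v',h')$. Then
$\|p-p'\|_1\leq24t\ell H\leq\ell$ and
$p'_v-p_v\geq6t\ell\,r/(r+1)$, contrary to \eqref{wall}.

All these sets lie in a cube of at most twice the volume of the given
one, since $(1+\frac1{2r})^r<2$. Hence $E$ has relative measure at most
$2/H\leq Ct$. Apply Lemma \ref{level} with $M=r$.
\end{proof}

\begin{lemma}\label{tail}
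For $T\geq60$ we have
\[
\limsup_n\E(J-T)_+\leq Cr(1+g)(T+\log r)e^{-T/20}.
\]
\end{lemma}
\begin{proof}
Fix a regular $x$, a face $v$, an integer $y$ and
$\ell\in[2^j,2^{j+1})$. Let $s\geq60$ and $1\leq M\leq e^{s/10}$.
Consider a cube in $\Omega$, of side between $M\ell$ and $2M\ell$, lying
in a slice transverse to $v$. We claim that the set
\begin{equation}\label{marked}
\big\{p:\ Y[\bb]\leq y,\quad Y[\bb+3t\ee_v]\geq y+s-1\big\}
\end{equation}
has relative measure at most $C(\varepsilon_j+1/M)$ in this cube.

Let $p^1,\ldots,p^N$ be a maximal $\ell$-separated family of points of
\eqref{marked} in the cube, and put $\lambda=e^y$. Then
$N\leq(3M)^8$, so $4N<e^{s-1}$. By \eqref{regular},
\[
\rho\Big(\bigcap_i\big(x+B(p^i+\ell\bb)\big)\Big)\geq e^{-3N\lambda}
>N\exp(-e^{s-1}\lambda).
\]
Each set $x+B(p^i+\ell\bb+\ell\ee_v)$ has measure at most
$\exp(-e^{s-1}\lambda)$. So there is one point $z$ lying in
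$B(p^i+\ell\bb)\setminus B(p^i+\ell\bb+\ell\ee_v)$ for all $i$.
Proposition \ref{boundary} now bounds $N$ and proves the claim.

Put $\varepsilon(\ell)=\varepsilon_j+\ell/\Lambda$ and
$T_\ell=10\log(1/\varepsilon(\ell))$. Then $T_\ell\to\infty$ uniformly.
Since $(\varepsilon_j)$ is summable, $\ell\geq L^{3/4}$ and
$L/\Lambda\to0$, we also have
\begin{equation}\label{summable}
\log L\cdot\E\,\varepsilon(\ell)\to0.
\end{equation}

For $60\leq s\leq T_\ell$ take $M=e^{s/10}$. Then $M\ell\leq\Lambda$ and
$\varepsilon_j\leq1/M$. Applying Lemma \ref{level} for each face, with
$\gamma=C/M$, we get
\[
\PP(x\text{ regular},\ J\geq s,\ T_\ell\geq s)\leq
Cr(1+g_n)(s+\log r)e^{-s/20}.
\]
Integration over $s\geq T$ gives the required bound for
$\E(\min(J,T_\ell)-T)_+$.

Finally take $s=T_\ell$ and $M=1/\varepsilon(\ell)$. The quantity
$(J-T_\ell)_+$ is at most the number of pairs $(v,y)$ for which $p$ lies
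in \eqref{marked}. Only $O(\log L)$ values of $y$ occur. Hence
$\E(J-T_\ell)_+\to0$ by \eqref{summable}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jumps}]
We have $\E J\leq3+T\,\PP(J\geq3)+\E(J-T)_+$. Take $T=60\log r$. As $r$
is large, Lemmas \ref{collar} and \ref{tail} give
$\limsup\E J\leq4+g$. By \eqref{lower},
\[
\tfrac12g\log r\leq4+g+\liminf_n\E J'\leq4+g+\log(3r+3).
\]
Hence $g\leq3$. If $g\geq33/\log r$, the first inequality gives
$\liminf\E J'\geq9.5$. Since $\log100<4.7$ and $J'\leq\log(3r+3)$ for
regular $x$, the second assertion follows.

For the last assertion, fix $T\geq60$. By \eqref{lower}, admissibility
and Lemma \ref{tail},
\[
D(1-\tau)\leq\tau\big(T+\log(3r+3)\big)+R,\qquad R\geq0,\quad
\limsup_n\E R\leq\gamma(T)\tau.
\]
Here $\gamma(T)$ does not depend on $\tau$, and $\gamma(T)\to0$ as
$T\to\infty$. Since $D\leq1$, it follows that
\[
\limsup_n\E\big(D(1-\tau)^2\big)\leq
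2\tau^2\big(T+\log(3r+3)\big)^2+2\gamma(T)\tau.
\]
Divide by $\tau$, let $\tau\to0$, and then let $T\to\infty$.
\end{proof}

\section{Extremal systems and translates}\label{extremal}

Let $\Phi(s)$ be the supremum of the biases of $s$-systems, and put
$\Phi(s)=0$ if there are none. There are none for $s>1$, because a
window of size $L$ has $O(e^L)$ cells. A diagonal choice of terms shows
that the supremum is attained, and that $\Phi$ is upper semicontinuous
on $(0,\infty)$.

Put $\delta_0=100/\log r$, and suppose that Theorem \ref{tool} is false.
Then $(s-\delta_0)\Phi(s)$ attains a positive maximum at some
$\delta\in(\delta_0,1]$. Put $\beta=\Phi(\delta)$ and
$\kappa=\beta/(\delta-\delta_0)$. For $s>\delta_0$ we have
$\Phi(s)\leq\beta(\delta-\delta_0)/(s-\delta_0)$, and $\Phi\leq1$
everywhere. So, if $A$ is large enough, the polynomial
\[
\Psi(s)=\beta-\kappa(s-\delta)+A(s-\delta)^2
\]
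satisfies $\Psi\geq\Phi$ on $(0,\infty)$ and $\Psi\geq1$ on
$(-\infty,2\delta/3]$.

Fix a $\delta$-system with $\avg_\Omega|\hat\rho|\to\beta$, and use the
notation of Sect.~\ref{growth} for it. For $p\in\Pi$, choose $\phi(p)$
of modulus one with $\phi(p)\hat\rho(p)=|\hat\rho(p)|$. For a fixed cube
$\omega\subset\Pi$, consider the random variables
\[
f_\omega=\avg_{p'\in p+\ell\omega}
\operatorname{Re}\big(\phi(p')\chi(x(p'))\big),\qquad
s=\frac{Y[\bb]}{\log\ell}=\frac{\delta-D(u)}u.
\]
Since $\ell=o(\Lambda)$, we have $\E f_\omega\to\beta$.

\begin{lemma}\label{local}
For every admissible $\tau$, every $\omega$ and every $\varepsilon>0$,
we have $\PP(f_\omega>\Psi(s)+\varepsilon)\to0$.
\end{lemma}
\begin{proof}
Suppose not. The variable $s$ is bounded and $\Psi$ is continuous. So
there is a number $s_1$ such that, along a subsequence, the event
\[
\mathcal E=\{s\geq s_1,\ f_\omega>\Psi(s_1)+\varepsilon/2\}
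\]
has probability bounded below. As $f_\omega\leq1$, we have
$s_1>2\delta/3$.

Let $p'$ be uniform in $p+\ell\omega$, and put $\ell'=\ell/\log L$. For
a constant $A'$ depending on $\omega$ we have
$Y[\bb]\leq Y(x,p'+A'\ell\bb)$. Given $\ell$, the law of $p'$ is within
$o(1)$, in total variation, of the uniform law on $\Omega$. Hence
\eqref{identity} gives
\[
\E\big(Y(x,p'+A'\ell\bb)-Y(x,p'+\ell'\bb)\big)=o(\log L).
\]
So we can fix $p$, $\ell$ and a set of $x$ of measure bounded below on
which $\mathcal E$ holds and
\[
Y(x,p'+\ell'\bb)\geq(s_1-o(1))\log\ell
\]
for a proportion $1-o(1)$ of the points $p'$. The right side exceeds the
lower truncation level, because $\ell\geq L^{3/4}$. The same inequality
therefore holds for $\log I$.

Let $\rho'$ be the normalized restriction of $\rho$ to this set. Then
$I_{\rho'}\geq I_\rho-O(1)$. Thus $(\rho',p+\ell\omega,\ell')$ is an
$s_1$-system whose bias is at least $\Psi(s_1)+\varepsilon/2>\Phi(s_1)$.
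This is a contradiction.
\end{proof}

\begin{corollary}\label{homog}
For all small admissible $\tau$ we have $g\geq\delta/3$. Moreover,
$\limsup_n\E|s-\delta|$ and $\limsup_n\E|f_\omega-\beta|$ are $O(\tau)$.
\end{corollary}
\begin{proof}
We have $s-\delta=(\delta(1-u)-D(u))/u$ and $D(u)\leq D(1-\tau)$. Hence
\[
\E(s-\delta)\geq\frac{\delta\tau}2-\frac{g_n\tau}{1-\tau},\qquad
|s-\delta|\leq2\big(\tau+D(1-\tau)\big).
\]
By Proposition \ref{jumps}, in the limit $\E|s-\delta|=O(\tau)$ and
$\E(s-\delta)^2=o(\tau)$. Lemma \ref{local} gives
$\beta\leq\E\Psi(s)+o(1)$, that is,
\[
\kappa\,\E(s-\delta)\leq A\,\E(s-\delta)^2+o(1).
\]
It follows that $g\geq\delta/3$ for small $\tau$. The same lemma gives
$\limsup\E(f_\omega-\beta)_+=O(\tau)$. Since $\E f_\omega\to\beta$, the
last assertion follows.
\end{proof}

We can now construct the large set and its translate.

\begin{proposition}\label{split}
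Let $\varepsilon>0$ be small and let $K$ be large. There are arbitrarily
large numbers $\ell'$ for which one can find a probability measure
$\rho'$ on $X$, a cube $\Omega'$ of side $K\ell'/(2r^2)$ and a point
$a\in X$ such that:
\begin{itemize}
\item[(i)] $I_{\rho'}(x,p'+\ell'\bb)\geq(\ell')^{\delta-2\varepsilon}$
for all $x\in X$ and $p'\in\Omega'$;
\item[(ii)] $a\notin B(p'+\ell'\ee_0)$ for all $p'\in\Omega'$;
\item[(iii)] $\avg_{p'\in\Omega'}|\cos\pi a(p')|\,|\hat\rho'(p')|
\geq\beta-2\varepsilon$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: choice of the window.} Recall that $\theta=r^{-2}$. For
$0\leq v\leq r+1$ put
\[
c^v=\bb+t\sum_{w<v}\ee_w,\qquad d^v=(1+\theta)c^v.
\]
Thus $c^0=\bb$ and $c^{r+1}=Q\bb$. Consider the following conditions:
\begin{itemize}
\item $x$ is regular, $J'\geq\log100$ and $s\geq\delta-\varepsilon$;
\item $Y[d^v]\leq Y[c^v]+\log2$ for every $v$;
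\item $f_\omega\geq\beta-\varepsilon$ for each of the finitely many
cubes $\omega=\omega_{v,w}(k)$.
\end{itemize}
By \eqref{tele} and $g\leq3$, the second condition fails with
probability at most $C/r$. Fix a sufficiently small admissible $\tau$.
By Corollary \ref{homog} and Proposition \ref{jumps}, all the conditions
hold together with probability at least $1/\log r$ for large $n$.

When they hold, let $\lambda$ be the least power of $1.1$ with
$\log\lambda\geq\max_vY[\bb+3t\ee_v]$. Then
\[
\max(L^{\delta/2},\ell^{\delta-\varepsilon})\leq\lambda\leq L^\delta/90,
\qquad I[\bb+3t\ee_v]\leq\lambda\ \text{ for all }v.
\]
Also $I[d^0]\leq2\lambda$ and $I[d^{r+1}]\geq90\lambda$. Note that
\begin{equation}\label{step}
d^{v+1}\leq d^v\vee(\bb+2t\ee_v).
\end{equation}
So \eqref{regular} gives $I[d^{v+1}]\leq6\max(I[d^v],\lambda)$. The first
term of the sequence $I[d^v]$ exceeding $8\lambda$ is therefore at most
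$48\lambda$. Hence there is $v\leq r$ with $I[d^v]>8\lambda$ and
$I[d^{v+1}]\geq I[d^v]+\lambda/r$. Using the second condition, we obtain
\begin{equation}\label{three}
I[\bb+3t\ee_v]\leq\lambda,\qquad I[c^v]\geq4\lambda,\qquad
I[d^{v+1}]\geq I[d^v]+\lambda/r.
\end{equation}
There are $O(\log L)$ possible pairs $(\lambda,v)$. We may thus fix
$p,\ell,\lambda,v$ and a compact set $\mathcal X_0$, with
$\rho(\mathcal X_0)\geq1/L$, on which \eqref{three} and the third
condition hold.

\emph{Step 2: the translate.} Consider the set of $x\in\mathcal X_0$
for which
\[
\rho\big(\mathcal X_0\cap(x+B[d^v])\big)\leq
e^{-\lambda/r}\rho(x+B[d^v]).
\]
The sets $x+B[d^v]$ are preimages of arcs of equal length. Among those
centred in the set under consideration, we can choose a subfamily which
covers it with multiplicity at most $3$. So this set has measure at most
$3e^{-\lambda/r}$.

By \eqref{three}, every other $x\in\mathcal X_0$ has a \emph{partner}
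$x'\in\mathcal X_0$ with $x'-x\in B[d^v]\setminus B[d^{v+1}]$. By
\eqref{step} and Lemma \ref{windows}(ii), $x'-x\notin B[\bb+2t\ee_v]$.

By Lemma \ref{low}, $\mathcal X_0$ meets at most $25e^\lambda$ cells of
the window $p+\ell(\bb+3t\ee_v)$. So there is a set
$\mathcal X_1\subset\mathcal X_0$ with
$\rho(\mathcal X_1)\geq e^{-2.5\lambda}$ which lies in one such cell, and
whose points all have a partner in one such cell. Fix
$x_1\in\mathcal X_1$ and put $a=x_1'-x_1$. Then
$a\in B[\bb]\setminus B[\bb+2t\ee_v]$. For $x\in\mathcal X_1$, the
element
\[
(x'-x)-(x_1'-x_1)=(x'-x_1')-(x-x_1)
\]
is a difference of two elements of $B[d^v]$, and also of two elements of
$B[\bb+3t\ee_v]$. By Lemma \ref{windows},
\begin{equation}\label{parallel}
x'-x-a\in B(p+\ell c^*-\ee_0),\qquad c^*=d^v\vee(\bb+3t\ee_v).
\end{equation}

\emph{Step 3: the measure.} In each cube $\omega_{v,w}(k)$ with $w<v$,
choose a finite net. Take it so fine that every point $\sigma'$ of the
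cube satisfies $\sigma'+2K^{-5}\bb\geq\sigma+K^{-5}\bb$ for some point
$\sigma$ of its net. Let $\mathcal W$ consist of the vectors
$\sigma+K^{-5}\bb$ for all net points $\sigma$, together with the vectors
$\bb+t\ee_w$ for $w<v$. The number $N=\#\mathcal W$ is bounded in terms
of $K$ and $r$.

Starting from $\mathcal X_1$, repeat the following operation as long as
possible. Suppose that $c\in\mathcal W$ is not yet \emph{frozen}, and
that some $(p+\ell c)$-cell contains at least a proportion
$e^{-\lambda/N}$ of the current set. Then intersect the set with this
cell, and declare $c$ frozen. We end with a set $\mathcal X$ of measure
at least $e^{-3.5\lambda}$. Let $\rho'$ be the normalized restriction of
$\rho$ to $\mathcal X$. If $c$ is not frozen, then
\begin{equation}\label{spread}
\rho'(x+B[c])\leq5e^{-\lambda/N}\qquad\text{for all }x.
\end{equation}

Some $\bb+t\ee_w$ with $w<v$ is not frozen. Otherwise we would have
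$\mathcal X\subset x+B[c^v]$ for $x\in\mathcal X$, and \eqref{three}
would give $\rho(\mathcal X)\leq e^{-4\lambda}$. Fix such a $w$. By
\eqref{spread} there is $a'\in\mathcal X-\mathcal X$ outside
$B[\bb+t\ee_w]$. This element lies in $B[\bb]$, and in $B[c]$ for every
frozen $c$.

\emph{Step 4: the cube.} Lemma \ref{free} applies to both $a$ and $a'$.
Choose $k$ for which its conclusion holds for both, and put
\[
\omega=\omega_{v,w}(k),\qquad\Omega'=p+\ell\omega,\qquad
\ell'=2K^{-5}\ell.
\]
By the conclusion for $a'$, no vector coming from the net of $\omega$ is
frozen. So \eqref{spread} gives (i) for large $n$.

For $\sigma\in\omega$, we can write
$\sigma+K^{-5}\ee_0=\sigma''+K^{-5}\bb$ with
$\sigma''=\sigma+K^{-5}(\ee_0-\bb)\in2\omega$. So the conclusion for $a$
gives (ii).

Since $w<v$, the definition of $\omega$ shows that
$\sigma+\frac14\theta t\,\ee_0\leq c^*$ for $\sigma\in\omega$. By
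\eqref{parallel} and Lemma \ref{windows}(iii),
\[
x'(p')=x(p')+a(p')+o(1)
\]
uniformly for $x\in\mathcal X$ and $p'\in\Omega'$. Both $x$ and $x'$
satisfy $f_\omega\geq\beta-\varepsilon$. Taking the mean of these two
inequalities, we get, for large $n$,
\[
\avg_{p'\in\Omega'}\operatorname{Re}\Big(\phi(p')\,\chi(x(p'))\,
\frac{1+\chi(a(p'))}2\Big)\geq\beta-2\varepsilon
\qquad(x\in\mathcal X).
\]
Integration with respect to $\rho'$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tool}]
Apply Proposition \ref{split} with $\varepsilon\to0$, $K\to\infty$ and
$\ell'\geq K$. By (i), the triples $(\rho',\Omega',\ell')$ form a
$\delta$-system. Its bias is at most $\Phi(\delta)=\beta$.

Fix $j_0$, and put $\zeta=\cos(\pi e^{-2^{j_0}-1}/q)<1$. By Lemma
\ref{windows}(iii), we have $|\cos\pi a(p')|\leq\zeta$ unless
$a\in B(p'+2^{j_0}\ee_0)$. By (ii) and Corollary \ref{noncon}, the latter
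happens on a proportion at most $C\sum_{j\geq j_0}\varepsilon_j+o(1)$ of
$\Omega'$. Passing to the limit in (iii), we obtain
\[
\beta\leq\zeta\beta+(1-\zeta)\,C\sum_{j\geq j_0}\varepsilon_j.
\]
Thus $\beta\leq C\sum_{j\geq j_0}\varepsilon_j$ for every $j_0$. This
contradicts $\beta>0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{uniform}}\label{proof}

We take $C_0\geq100$, and first pass from one Fourier coefficient to all
of them.

\subsection{The case of a system}\label{allk}
Let $(\rho,\Omega,L)$ be a $\delta$-system with $\delta>100/\log r$. We
claim that the law of $x(p)$ tends to $m$.

Let $k\neq0$ be an integer, and let $\rho_k$ be the image of $\rho$
under multiplication by $k$. Take $0<\delta'<\delta''<\delta$ and put
$c=p+L\bb$. By Lemma \ref{low}, the set of $x$ with
$I_{\rho_k}(kx,c)\leq L^{\delta'}$ is covered by at most
$25|k|\exp(L^{\delta'})$ preimages, under $x\mapsto x(c)$, of arcs of
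length at most $\eta(c)$. If such a preimage contains a point with
$I_\rho(x,c)\geq L^{\delta''}$, its measure is at most
$\exp(-L^{\delta''})$. It follows that $(\rho_k,\Omega,L)$ is again a
$\delta$-system. By Theorem \ref{tool}, $\E\chi(kx(p))\to0$. This proves
the claim.

\subsection{The case of invariant measures}
\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume $\alpha>0$. Lift $\nu_n$ to an invariant measure $\mu$ on
$X$, write $L=L_n$, and put
\[
H(\ell)=\{x:I_\mu(x,\ell\bb)\geq L^\delta\}.
\]
These sets increase with $\ell$. Since $L\ee_0\leq(r+1)L\bb$, we have
$\mu(H((r+1)L))\geq\alpha-o(1)$.

Put $A=\log L$. Among the numbers $LA^{2i}$ with $1\leq i\leq\sqrt A$, we
can choose $\ell$ such that
\[
\mu(H(A\ell))-\mu(H(\ell/A))\to0.
\]
Note that $\ell=L^{1+o(1)}$. Put $H=H(A\ell)$, and let $\Omega$ be the
cube of side $\sqrt A\,\ell$ centred at $0$.

For $p\in\Omega$, the set $\{x:I_\mu(x,p+\ell\bb)\geq L^\delta\}$ is
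contained in $H$. Some product of powers of the $q_i$ maps
$B(p+\ell\bb)$ into $B((\ell/A)\bb)$. By invariance of $\mu$, this set
therefore has measure at least $\mu(H(\ell/A))=\mu(H)-o(1)$.

Let $\rho$ be the normalized restriction of $\mu$ to $H$. We have shown
that $(\rho,\Omega,\ell)$ is a $\delta$-system. By Sect.~\ref{allk}, the
law $m_n$ of $x(p)$ in this system tends to $m$. Under $\mu$, the law of
$x(p)$ is $\nu_n$ for every $p$. Hence
$\nu_n\geq\mu(H)m_n\geq(\alpha-o(1))m_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\delta'$ with $C_0/\log r<\delta'<\delta$. The measures $\nu$
and $m$ are ergodic and distinct, hence mutually singular. Apply Theorem
\ref{uniform} with the exponent $\delta'$ and $\nu_n=\nu$. It gives
$\alpha=0$ for every sequence $L_n\to\infty$. So the set of $x$ with
\[
\nu\{y:\|y-x\|\leq e^{-L}\}>\exp(-L^{\delta'})
\]
has measure tending to $1$. As in Lemma \ref{low}, this set is covered
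by $O(\exp(L^{\delta'}))$ intervals of length $e^{-L}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
Let $N\to\infty$ through integers prime to $q$. Let
$A_N\subset N^{-1}\Z/\Z$ be $\Gamma$-invariant sets with at least
$\frac14\exp((\log N)^\delta)$ elements. The uniform measures on $A_N$
are $\Gamma$-invariant. Theorem \ref{uniform} applies to them with
$L=1+\log N$, a slightly smaller exponent, and $\alpha=1$. So they
converge to $m$.

For (b), take $A_N=aH/N$. If (a) failed for infinitely many $N$, then
for at least a quarter of the exceptional residues the sum would lie in
one quadrant of the complex plane. The sum is constant on
$\Gamma$-orbits, so these residues give an invariant set $A_N$. The mean
of $\chi$ on it has modulus at least $\varepsilon/\sqrt2$, which is a
contradiction.
\end{proof}

\end{document}
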